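\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tO}{\widetilde O}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[Radiation damping of a vortex pair]{Radiation damping of a vortex pair\\ in the Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
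Two vortices of degree one in the Gross-Pitaevskii equation
$i\p_tu+\Delta u+\e^{-2}u(1-|u|^2)=0$ on $\R^2$ rotate about each other and emit sound.
Ovchinnikov and Sigal predicted that their distance therefore grows like $t^{1/6}$.
We prove this law, with its constant, for even well-prepared data and for times up to
$T\e^{-4}$, where $T$ is arbitrary. The proof is a Gr\"onwall argument for the surplus
energy of Jerrard and Spirn, computed after the emitted sound has been subtracted.
\end{abstract}

\maketitle

\section{introduction}

This paper concerns the motion, over very long times, of two vortices of degree one in the
Gross-Pitaevskii equation
\begin{equation}\label{gp}
i\p_tu+\Delta u+\frac1{\e^2}u(1-|u|^2)=0,\qquad u:[0,\infty)\times\R^2\to\C .
\end{equation}
We identify $\R^2$ with $\C$. On bounded time intervals, in the limit $\e\to0$, vortices at
$\pm\xi$ obey the point vortex law
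\begin{equation}\label{pv}
\dot\xi=i\xi/|\xi|^2,
\end{equation}
and so they stay on a circle. For $\e>0$, however, \eqref{gp} describes a compressible fluid with
sound speed $\sqrt2/\e$, and a rotating pair is a source of sound. Ovchinnikov and Sigal \cite{OS}
found by formal asymptotics that the resulting loss of energy drives the vortices apart, at the rate
$\frac d{dt}|\xi|^6=3\pi\e^4$. We prove this law. The notation used in the statement is recalled in
Section \ref{ss.surplus}.

\begin{theorem}\label{T1}
There is an absolute constant $\alpha>0$ with the following property. Let $T,A\ge1$. Assume that
$u_0(-x)=u_0(x)$, that $u_0-U\in H^k(\R^2)$ for every $k$, and that
\begin{equation}\label{data}
\|J(u_0)-\pi(\delta_1+\delta_{-1})\|_{X^*_{\ln}}\le\e^{1/2},\quad
\E_\e(u_0)\le W_\e(1)+\e^{1/2},\quad \|\Delta u_0\|_{L^2}\le\e^{-A}.
\end{equation}
Let $u$ solve \eqref{gp} with initial data $u_0$. If $\e<\e_0(T,A)$, then there is a continuous path
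$\xi:[0,T\e^{-4}]\to\C$ such that for all $0\le t\le T\e^{-4}$,
\[
\|J(u(t))-\pi(\delta_{\xi(t)}+\delta_{-\xi(t)})\|_{X^*_{\ln}}\le\e^{3/4}
\]
and
\begin{equation}\label{law}
\big|\,|\xi(t)|^6-1-3\pi\e^4t\,\big|\le\e^\alpha .
\end{equation}
Moreover $|\xi(s)-e^{i(s-t)/|\xi(t)|^2}\xi(t)|\le\e^\alpha$ whenever $|s-t|\le1$.
\end{theorem}

In units where $\e=1$, the theorem says that two vortices which start at distance $2a_0\gg1$ are at
distance $2(a_0^6+3\pi t)^{1/6}(1+o(1))$ for all $t\le Ta_0^6$. During this time the pair makes on the
order of $a_0^4$ revolutions, and its size changes by a factor that is as large as we like.

The basic example of admissible data is the product of two translates of the degree one
Ginzburg-Landau vortex. The hypotheses also allow small even perturbations of it, and the
perturbation need not be localized.

\begin{remark}
The theorem has two restrictions. The data are even, which fixes the center of the pair. Also $T$ is
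fixed before $\e$, so we do not treat the limit $t\to\infty$ for a single solution.
\end{remark}

\subsection{point vortices and sound}

The point vortex law was derived from \eqref{gp} by Colliander and Jerrard \cite{CJ} and by Lin and
Xin \cite{LX}. Bethuel, Jerrard and Smets \cite{BJS} treated the plane with nonzero degree at infinity.
Jerrard and Spirn \cite{JS08,JS} gave quantitative versions, which for a pair hold up to times
$c|\ln\e|$. Del Pino, Juneman and Musso \cite{dPJM} constructed multi-vortex solutions on fixed time
intervals, and showed that the first correction to the point vortex law is governed by a linear wave
equation. On these time scales the cumulative effect of radiation is not visible. To our knowledge, it
has not been established rigorously before for vortices of \eqref{gp}.

The exponent $1/6$ goes back to Klyatskin's computation \cite{Kl} for a classical compressible fluid. The
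pair acts as a rotating quadrupole and radiates the power $\pi^2\e^4|\xi|^{-6}$. If this is drawn from
the interaction energy $-2\pi\ln|\xi|$, then \eqref{law} follows. The difficulty is to show that nothing
else happens during $\e^{-4}$ revolutions. The errors in the known descriptions of the solution are far
larger than the field that is radiated. In addition, the rotation can feed energy into these errors, so
that a direct stability estimate loses a constant factor in each revolution.

Radiation damping has been proved for small bound states of dispersive equations, beginning with Soffer
and Weinstein \cite{SW}. Those arguments use dispersive estimates for the linearized operator. We use
no such information about the vortex, and energy that might be trapped in the cores does no harm.

\subsection{infinite-energy solutions and the surplus energy}\label{ss.surplus}

Fix a smooth even function $U$ equal to $(x/|x|)^2$ outside a compact set. For $v\in U+H^1$ let
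\[
e_\e(v)=\tfrac12|\nabla v|^2+\tfrac1{4\e^2}(|v|^2-1)^2,\qquad j(v)=\im(\bar v\nabla v),\qquad
J(v)=\tfrac12\operatorname{curl}j(v),
\]
\[
\E_\e(v)=\lim_{s\to\infty}\Big(\int_{B_s}e_\e(v)\,dx-4\pi\ln s\Big).
\]
By Bethuel and Smets \cite{BS}, equation \eqref{gp} has a unique global solution in $C(\R;U+H^1)$, and
$\E_\e$ is conserved. Evenness and higher Sobolev regularity persist.

Following \cite{JS}, we let $\|\mu\|_{X^*_{\ln}}$ be the supremum of $\int\phi\,d\mu$ over $\phi\in C^1_c$ with
$(1+\ln^+|x|)|\nabla\phi|\le1$. The map $v\mapsto J(v)$ is continuous from $U+H^1$ to this norm
\cite[Lemma 1]{JS}. A pair at $\pm a$ has the current and energy
\[
j_a=\nabla\arg(x^2-a^2),\qquad W_\e(a)=2(\pi|\ln\e|+\gamma)-2\pi\ln|2a|,
\]
where $\gamma$ is the constant of \cite{BBH}. The \emph{surplus energy} of $v$ is $\E_\e(v)-W_\e(a)$.
We put $\Omega_a=\{x:|x-a|,\,|x+a|\ge\frac1{10}\}$. Our variational input is the following special case
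of Propositions 1--3 of \cite{JS}.

\begin{theorem}[Jerrard and Spirn]\label{T.JS}
Given $\bar a,M\ge1$, there are $c,C>0$ such that the following holds for small $\e$. Let $v\in U+H^1$ and
$\frac12\le|a|\le\bar a$, and assume that $\E_\e(v)\le W_\e(a)+M$. Put
$d=\|J(v)-\pi(\delta_a+\delta_{-a})\|_{X^*_{\ln}}$.

{\rm(i)} If $d\le c$, there are points $\xi_\pm$ within $\frac1{100}$ of $\pm a$ such that
$\|J(v)-\pi(\delta_{\xi_+}+\delta_{\xi_-})\|_{X^*_{\ln}}\le\e|\ln\e|^C$. Also
$\int_{B_s}e_\e(v)\le\E_\e(v)+4\pi\ln s+1$ for $s\ge4\bar a$.

{\rm(ii)} If $d\le\e^{3/4}$, then
\[
\int_{\Omega_a}e_\e(|v|)+\Big|\frac{j(v)}{|v|}-j_a\Big|^2dx\le8\big(\E_\e(v)-W_\e(a)\big)+\e^{1/3}.
\]
\end{theorem}

\subsection{plan of the proof}

The central idea is taken from \cite{JS08,JS}. A surplus energy $\Sigma$ produces an error of size $\sqrt\Sigma$ in
the velocity of a vortex, which is too large for Gr\"onwall's inequality. After averaging in time and using
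conservation of mass, only an error of size $\Sigma$ remains. In our problem the surplus energy of $u$
does not stay small, because it includes the emitted sound. We proceed as follows.
\begin{itemize}
\item In Section \ref{s.wave} we define a linear outgoing wave $\Psi$, driven by the actual vortices. We
let $\Sigma$ be the surplus energy of $u$ with this wave removed. The subtraction is in the spirit of the
modulated energy of \cite{Se}.
\item In Section \ref{s.period} the averaging argument shows that the pair rotates with the frequency given by
\eqref{pv}, up to an error $O(\Sigma)$.
\item In Sections \ref{s.low} and \ref{s.decay} we show that the remainder does not linger at distance $1/\e$
from the pair, which is the wavelength of the sound. Low frequencies are handled by Lighthill's equation \cite{Li},
with the source expressed through the vorticity as in M\"ohring \cite{Mo}. The other frequencies are handled by a
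multiplier of Morawetz type \cite{Mor}.
\item In Section \ref{s.balance} we compare the fluxes of energy and angular momentum. They cancel in the
equation for $\Sigma$, except for the error in the frequency multiplied by the radiated flux. This term has size
$\e^4\Sigma$, so Gr\"onwall's inequality works up to time $T\e^{-4}$. The proof is completed in Section
\ref{s.end}.
\end{itemize}

\section{preliminaries}

\subsection{notation and parameters}

We write $h=\e^2$, $L=|\ln\e|$, $\bar a=(2+3\pi T)^{1/6}$ and $\langle s\rangle=1+|s|$. We fix a smooth nonincreasing
function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

The letter $N$ denotes an absolute exponent. It is increased finitely many times, and it never depends
on the integer $p$ that we now introduce. We fix $p\ge100$ with $p\ge60N$ for the final value of $N$, and put
\[
\kappa=1/p,\qquad r_0=\e^{6\kappa},\qquad r_1=\e^\kappa,\qquad\Sigma_*(t)=\e^\kappa e^{Kh^2t}.
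\]
Thus $r_0^{-N}\le\e^{-1/10}$. Constants $R\in(0,\frac12)$, $K\ge1$ and $\e_0$ will be chosen in Section \ref{s.end}, in this
order. Constants $C$ and $O(\cdot)$ depend only on $T$ and $A$. Constants $C_R$ and $O_R(\cdot)$ may also depend on $R$. We write
$f\lesssim g$, or $f=\tO(g)$, if $|f|\le C'L^Cg$ with $C'$ depending on $T,A,R,K$. In particular
$\Sigma_*\lesssim\e^\kappa$ on $[0,Th^{-2}]$.

\subsection{vortex positions}

Let $\chi^0(x)=\chi(|x|/2\bar a)$. We define $\xi(t)$, by continuation from a point near $1$, and $\lambda(t)$ by
\[
\xi(t)^2=\frac1{2\pi}\int x^2\chi^0\,J(u(t))\,dx,\qquad\lambda=|\xi|^2 .
\]
Let $t_1\le Th^{-2}$ be the largest time such that $\frac12\le|\xi|\le\bar a$ on $[0,t_1]$. On this interval
$\E_\e(u)\le W_\e(\xi)+C$. We apply Theorem \ref{T.JS}(i). Since $u$ is even, $\int x\chi^0J(u)=0$, so that
$|\xi_++\xi_-|\lesssim\e$. By continuity in $t$, it follows that on $[0,t_1]$,
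\begin{gather}
\|J(u)-\pi(\delta_\xi+\delta_{-\xi})\|_{X^*_{\ln}}\lesssim\e,\label{jac}\\
\int_{|x|\le1/\e}e_\e(u)\,dx\le CL,\qquad
\int_{\Omega_\xi}e_\e(|u|)+\Big|\frac{j(u)}{|u|}-j_\xi\Big|^2dx\le C.\label{rough}
\end{gather}
At $t=0$ we have $\xi=1+O(\e^{1/2})$, and the last integral is $O(\e^{1/3})$.

\subsection{a H\"older bound}

The next lemma will let us pass from small energy to pointwise smallness. Its proof uses a modified
energy, as in \cite{PTV}.

\begin{lemma}\label{L.holder}
On $[0,t_1]$ we have $\|u(t)\|_{C^{1/2}(\R^2)}\le\e^{-C}$.
\end{lemma}

\begin{proof}
Let $\psi(t,x)=u(\e^2t,\e x)$, which solves \eqref{gp} with $\e=1$, and let $\eta=|\psi|^2-1$. Put
$B=2(1-\chi^0(\e x))\nabla\arg x$ and $f=\nabla\psi-iB\psi$. By \eqref{rough}, the functions $f$, $\nabla|\psi|$ and $\eta$ are $\tO(1)$ in $L^2$.
Sobolev's inequality for $|\psi|-1$ then gives $\|\eta\|_{L^4}\lesssim1$.

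Let $\Pi_>$ be a smooth projection on frequencies above $1$. Since $B$ is bounded in $L^4\cap L^\infty$, and $\nabla B$ in
$L^2\cap L^\infty$, we have $\|\Pi_>\nabla\psi\|_{L^2}+\|(1-\Pi_>)\nabla\psi\|_{L^4}\lesssim1$. Moreover
\[
|\nabla(\eta\psi)|\le|\eta|(|f|+|\psi|)+2(1+|\eta|)\,|\nabla|\psi||
\]
is $\tO(1)$ in $L^{4/3}+L^2$. Strichartz' inequality for $\Pi_>\nabla\psi$ shows that
$\|\nabla\psi\|_{L^4(I\times\R^2)}\lesssim1$ for intervals $I$ of length at most one. A direct computation gives
\[
\frac d{dt}\int|\psi_t|^2-\tfrac12|\nabla\eta|^2-\eta^2-\tfrac23\eta^3=2\int\eta_t|\nabla\psi|^2 .
\]
Let $Y=1+\sup_t\|\psi_t\|_{L^2}$. The equation gives $\|\Delta\psi\|_{L^2}\lesssim Y$, and interpolation on unit discs gives
$\|\psi\|_{L^\infty}\lesssim Y^{1/2}$. We integrate the identity over a time at most $T\e^{-6}$ and use \eqref{data}. This yields
$Y^2\lesssim\e^{-C}+\e^{-6}Y^{3/2}$. Hence $Y\le\e^{-C}$, and the lemma follows by local Sobolev embedding.
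\end{proof}

\subsection{the scale of the sound}

From now on we use the variable
\[
y=\e x/\sqrt2=re^{i\vt}.
\]
Derivatives and integrals refer to $y$ unless $x$ is indicated. We write $\p=\frac12(\p_1-i\p_2)$ and
$\chi_a=\chi(r/a)$, and a prime denotes $d/dr$. Put
\[
\rho=|u|^2=1+hn,\qquad j=\im(\bar u\nabla u),\qquad S=\re(\nabla u\otimes\nabla\bar u)+\tfrac12n^2I,\qquad e=\tfrac12\operatorname{tr}S .
\]
Then $e\,dy=e_\e(u)\,dx$, and \eqref{gp} reads $iu_t+\frac h2\Delta u=nu$. The laws of mass and momentum are
\begin{equation}\label{cons}
n_t+\dv j=0,\qquad j_t+\nabla\Lambda n+h\dv S=0,\qquad\Lambda:=1-\tfrac{h^2}4\Delta .
\end{equation}
Where $u=\sqrt\rho\,e^{i\theta}$ does not vanish, we have $j=\rho\nabla\theta$ and
\begin{equation}\label{phase}
\theta_t+\Lambda n=-\frac h2|\nabla\theta|^2+\frac{h^3|\nabla n|^2}{8\rho^2}-\frac h4\Delta(hn-\ln\rho).
\end{equation}
Linear sound waves are governed by $\Box=\p_t^2-\Delta\Lambda$.

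A \emph{test function of scale $\nu$} is a function $\zeta=\nu^{-2}\zeta_0(y/\nu)$, where $\zeta_0$ is smooth, even, supported in
$\{\frac14<r<4\}$, and $\|\zeta_0\|_{C^{100}}\le1$. We put $\bar\nu=\max(\nu,1)$ and
\[
G(s,r)=\Big\langle\frac{s+r}{\bar\nu}\Big\rangle^{-1/2}\Big\langle\frac{s-r}{\bar\nu}\Big\rangle^{-3/2},\qquad
\cG f(t)=\bar\nu^{-2}\int_0^t\!\!\int G(t-s,r)|f(s,y)|\,dy\,ds .
\]

\begin{lemma}\label{L.kernel}
Let $\zeta$ be a test function of scale $\nu$. Let $\Box\cZ=0$, with initial data $(\cZ,\p_t\cZ)$ equal to
\[
\mathrm{(I)}\ \ (0,\nu\zeta),\qquad\text{or}\qquad\mathrm{(II)}\ \ (\Delta^{-1}\zeta,0),\ \text{ where }\textstyle\int\zeta=0 .
\]
Then for times up to $Th^{-2}$,
\begin{equation}\label{kernel}
\bar\nu|\nabla_{t,y}\cZ|+\bar\nu^2\sum_{a=2}^5|\nabla^a_{t,y}\cZ|\le C(1+\nu^{-N})\,G .
\end{equation}
On the same time interval,
\begin{align}
\|\cG f\|_{L^2_t}&\lesssim\min\big\{h^{-1}\|f\|_{L^\infty_tL^1_y},\ \|\langle r\rangle^{1/2}f\|_{L^2_{t,y}}\big\},\label{schur}\\
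\Big\|\bar\nu^{-1}\!\int G(t,r)|f_0|\,dy\Big\|_{L^2_t}&\le C\bar\nu^{1/2}\min\{\|f_0\|_{L^2},\|f_0\|_{L^1}\}.\label{schur0}
\end{align}
\end{lemma}

\begin{proof}
1. For \eqref{kernel} we may take $\nu=1$. Indeed, if $\nu>1$ we rescale, which replaces $h$ by $h/\nu$. If $\nu<1$ we use
$\|\zeta\|_{C^{100}}\le\nu^{-102}$.

The dispersion relation is $\omega=|k|(1+h^2|k|^2/4)^{1/2}$, and $|\nabla^a(\omega-|k|)|\le Ch^2|k|^{3-a}$. Since $th^2\le T$, we can absorb
$e^{\pm it(\omega-|k|)}$ in the amplitude. Each derivative in \eqref{kernel} is then a sum of two integrals
$\int e^{i(y\cdot k\pm t|k|)}m_\pm(k)\,dk$, with $|\nabla^am_\pm|\le C|k|^{-a}\langle k\rangle^{-10}$ for $a\le10$. By the usual stationary phase estimate,
the dyadic piece $|k|\approx\mu$ is bounded by
$C\mu^2\langle\mu\rangle^{-10}\langle\mu(t+r)\rangle^{-1/2}\langle\mu(t-r)\rangle^{-2}$. Summing over $\mu$ gives \eqref{kernel}.

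2. Write $G=G_1^{1/2}G_2$, where $G_2$ is the second factor in the definition of $G$. For $f\ge0$, the Cauchy-Schwarz inequality bounds
$(\iint Gf)^2$ by each of
\[
\iint G_1G_2f\cdot\iint G_2f,\qquad\iint G_1G_2\langle r\rangle^{-1}\cdot\iint G_2\langle r\rangle f^2 .
\]
The first factors are $\tO(\bar\nu\|f\|_{L^\infty L^1})$ and $\tO(\bar\nu^2)$. We integrate the second factors in $t$, using
$\int G_2\,dt\le C\bar\nu$, and obtain \eqref{schur}. The $L^2$ bound in \eqref{schur0} follows in the same way from
$\int G_1G_2\,dy\le C\bar\nu^2$. The $L^1$ bound is Minkowski's inequality.
\end{proof}

\section{the outgoing wave}\label{s.wave}

Fix $\tau\in[0,t_1]$. For $t\in[0,\tau]$ let $q_t(s)=\xi(t)^2e^{2i(s-t)/\lambda(t)}$, which is the value of $\xi(s)^2$ predicted by \eqref{pv}. Define
\[
q=0\ \text{ on }(-\infty,-\tfrac1\e),\quad q=q_0\ \text{ on }[-\tfrac1\e,0),\quad q=\xi^2\ \text{ on }[0,\tau],\quad q=q_\tau\ \text{ on }(\tau,\infty).
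\]
Fix $m\in C_c^\infty(0,\infty)$ equal to $1$ on $[2/\bar a^2,8]$. Let $k=k(\omega)>0$ solve $\omega^2=k^2+h^2k^4/4$, and put
$F_\omega(r)=-\frac{i\pi}4k^2H^{(2)}_2(kr)$, where $H^{(2)}_2$ is the Hankel function. We set
\begin{equation}\label{Psi}
\Psi(t,y)=-\frac h2\im\Big[\frac{e^{-2i\vt}}{2\pi}\int\!\!\int m(\omega)F_\omega(r)e^{i\omega(t-s)}d\omega\ q(s)\,ds\Big].
\end{equation}
We define $n_\Psi$ by the same formula with the extra factor $-i\omega/(1+h^2k^2/4)$. Finally,
\[
q_m(t)=\frac1{2\pi}\int\!\!\int m(\omega)e^{i\omega(t-s)}d\omega\ q(s)\,ds,\qquad\Phi=\Psi+\frac h2\im\frac{q_m}{y^2}.
\]
Singularities of the form $r^{-2}e^{-2i\vt}$ are read as principal values. Let
\[
P(r)=r^{-7}\ \text{ if }r\le1,\qquad r^{-1/2}\ \text{ if }1<r\le4Th^{-2},\qquad r^{-2}\ \text{ otherwise}.
\]
We will often use that, with integrals over $\{r\ge R\}$,
\begin{equation}\label{Pint}
\int P^2+rP^4\lesssim h^{-2},\qquad\int P^3+P/r\lesssim h^{-1},\qquad\int P^4+P^2/r\lesssim1 .
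\end{equation}

\begin{lemma}\label{L.wave}
For $r>0$ we have $\p_tn_\Psi+\Delta\Psi=0$ and $\Psi_t+\Lambda n_\Psi=0$. For $t\in[0,\tau]$,
\begin{equation}\label{Pbd}
|\nabla^a_{t,y}\Psi|+|\nabla^a_{t,y}n_\Psi|\le ChP\qquad(a\le5).
\end{equation}
At $t=0$ one can replace $P$ by $r^{-3}$ for $r\ge2/\e$. For $r\le1$ we have $|\nabla\Phi|\le Ch/r$. In the sense of distributions on $\R^2$,
\begin{equation}\label{source}
\p_tn_\Psi+\Delta\Phi=0,\qquad
\langle\Box n_\Psi,Z\rangle=2\pi h\im\big(\dot q_m\,\p^2Z(0)\big)+O\big(h^3|\nabla^4Z(0)|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $E_k=-\frac i4H_0^{(2)}(kr)$ and $E_0=-\frac1{2\pi}\ln r$, so that $-\Delta E_k-k^2E_k=\delta_0$. Then $F_\omega e^{-2i\vt}=4\pi\p^2E_k$ and
$y^{-2}=4\pi\p^2E_0$. All the identities follow from $\Delta(E_k-E_0)=-k^2E_k$ and
\[
\Box(e^{i\omega t}E_k)=e^{i\omega t}\big(1+\tfrac{h^2}4(k^2-\Delta)\big)\delta_0 .
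\]
The bound on $\Phi$ follows from $F_\omega=r^{-2}+k^2/4+O(r^2\ln r)$ and the corresponding expansion of $F_\omega'$.

Let $\mathcal K(s,r)=\int mF_\omega e^{i\omega s}d\omega$. For $r\le1$, its derivatives of order $a$ are $O(r^{-2-a}\langle s\rangle^{-10})$. For $r\ge1$,
$F_\omega$ is $r^{-1/2}e^{-ikr}$ times a function with bounded derivatives, and $k(\omega)=\omega+O(h^2)$ with all derivatives. Integration by parts
in $\omega$ shows that $\mathcal K$ and its derivatives are $O(r^{-1/2}\langle s-r\rangle^{-10})$, provided $r\le4Th^{-2}$ or $s\le r/2$. Since $q$ is
bounded and only $s\le t+1/\e$ contributes to \eqref{Psi}, the bounds follow. The same argument applies to $n_\Psi$.
\end{proof}

We now remove the wave from $u$. With $\beta=1-\chi_R$, let
\[
\tilde u=u\,e^{-i\beta\Psi}(1+h\beta n_\Psi)^{-1/2},\qquad\Sigma^\tau(t)=\E_\e(\tilde u(t))-W_\e(\xi(t)).
\]
By Lemma \ref{L.wave}, $\tilde u\in U+H^1$ depends continuously on $(\tau,t)$, and hence so does $\Sigma^\tau(t)$. At $t=0$,
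\begin{equation}\label{wave0}
\|\nabla\Psi\|_{L^2(r\ge r_0)}+\|n_\Psi\|_{H^1(r\ge r_0)}+\|r^{-1}\nabla\Psi\|_{L^1(r\ge R)}\lesssim\e^{3/2}.
\end{equation}
Expanding the energy and using \eqref{rough}, we find $\E_\e(\tilde u(0))=\E_\e(u_0)+\tO(\e^{3/2})$. Therefore
\begin{equation}\label{Sigma0}
\Sigma^\tau(0)\le C\e^{1/2}.
\end{equation}

\emph{From here to the end of Section \ref{s.balance} we assume that}
\begin{equation}\label{H}
\Sigma^\tau(t)\le\Sigma_*(t)\qquad\text{for }0\le t\le\tau,
\end{equation}
and all statements refer to $t\in[0,\tau]$. For $r\ge r_0$ we will compare $(n,\theta)$ with
\[
\bar n=n_\Psi-2h/r^2,\qquad\bar\theta=2\vt+\Psi .
\]
The remainder is described by
\[
\sigma=n-\bar n,\qquad\varphi=\theta-\bar\theta,\qquad b=\tfrac h2\nabla\sigma,\qquad w=(\sigma,b,\nabla\varphi).
\]
We also put $S_*=4\nabla\vt\otimes\nabla\vt$ and
\[
\cN=|w|^2+\cN',\qquad\cN'=(r^{-1}+hP)(|w|+hP).
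\]

\begin{lemma}\label{L.rem}
We have
\begin{equation}\label{coer}
\int_{\Omega_\xi}e_\e(|\tilde u|)+\Big|\frac{j(\tilde u)}{|\tilde u|}-j_\xi\Big|^2dx\le9\Sigma_* .
\end{equation}
For $|x|\ge2\bar a$ we have $|hn|\le\e^{\kappa/3}$, and $\theta-2\vt$ is single-valued and even. Moreover
\begin{equation}\label{wL2}
\int_{r\ge r_0}|w|^2\le C\Sigma_* .
\end{equation}
For $r\ge r_0$ we have $|S-S_*|+|n\nabla\theta|\le C\cN$, and
\begin{equation}\label{weq}
\sigma_t+\Delta\varphi=\dv F_1,\qquad\varphi_t+\Lambda\sigma=F_2+\Delta F_3,\qquad|F_i|\le Ch\,\cN .
\end{equation}
\end{lemma}

\begin{proof}
1. We have
\[
j(\tilde u)-j+\nabla(\beta\Psi)=-hn\nabla(\beta\Psi)-\frac{h\beta n_\Psi}{1+h\beta n_\Psi}\big(j-\rho\nabla(\beta\Psi)\big).
\]
By \eqref{rough}, \eqref{Pint} and \eqref{Pbd}, this is $\tO(h)$ in $L^1(dy)$. Hence $J(\tilde u)-J(u)$ is $\tO(\e)$ in $X^*_{\ln}$, a norm that
refers to the variable $x$. Now \eqref{coer} follows from \eqref{jac}, \eqref{H} and Theorem \ref{T.JS}(ii).

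2. Let $f=|\tilde u|-1$. By \eqref{coer}, $\int|\nabla_xf|^2+\e^{-2}f^2\,dx\le C\Sigma_*$ on every disc of radius $\e$ in $\Omega_\xi$. By Lemma \ref{L.holder}, the
H\"older norm of $f$ is at most $\e^{-C}$. The logarithmic Sobolev embedding of Brezis and Gallou\"et \cite{BG} gives
$|f|\le C(L\Sigma_*)^{1/2}$ at the center of the disc. This proves the bound on $hn$. The degree of $u$ on large circles is $2$, and $u$ is even,
so the claim about $\theta$ follows. We choose $\theta$ continuous in $t$.

3. For $r\ge r_0$, the phase $\tilde\theta$ of $\tilde u$ and the function $\tilde n=(|\tilde u|^2-1)/h$ satisfy
\[
\varphi=\tilde\theta-2\vt-\chi_R\Psi,\qquad\sigma=(1+h\beta n_\Psi)\tilde n-\chi_Rn_\Psi+2h/r^2 .
\]
Since $|j_\xi-2\nabla\vt|\le Chr^{-3}$, we deduce \eqref{wL2} from \eqref{coer} and \eqref{Pbd}. Equations \eqref{weq} follow from \eqref{cons} and
\eqref{phase}, with $F_1=-hn\nabla\theta$, $F_3=-\frac h4(hn-\ln\rho)$ and
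\[
F_2=-\frac h2\Big(|\nabla\theta|^2-\frac4{r^2}\Big)+\frac{h^3|\nabla n|^2}{8\rho^2}-\frac{2h^3}{r^4}.
\]
The pointwise bounds hold because $|n|+h|\nabla n|+|\nabla\theta-2\nabla\vt|\le C(|w|+hP)$.
\end{proof}

\section{motion of the pair during one revolution}\label{s.period}

The error in the next proposition is linear in the surplus energy. Its proof is a local version of the
averaging argument of \cite{JS08,JS}.

\begin{proposition}\label{P.period}
If $s,t\in[0,\tau]$ and $|s-t|\le1$, then
\[
|\xi(s)-e^{i(s-t)/\lambda(t)}\xi(t)|\le C\Sigma_*(t).
\]
\end{proposition}

\begin{proof}
In this proof all derivatives and integrals are in $x$. Note that $\tilde u=u$ for $|x|\le2\e^{-1/2}$.

1. Let $a(s)=e^{i(s-t)/\lambda(t)}\xi(t)$, which solves \eqref{pv}. We argue as long as $|\xi-a|\le\frac1{10}$, and the conclusion will show that this
holds throughout. Put $f=(x-a)\chi(4|x-a|)$ and $d(s)=\frac1\pi\int fJ(u)$. By \eqref{jac}, $d=\xi-a+\tO(\e)$. The momentum equation gives
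\[
\pi\dot d=\int f_sJ(u)-\int\nabla\nabla^\perp f:\Big(\nabla|u|\otimes\nabla|u|+\frac{j(u)}{|u|}\otimes\frac{j(u)}{|u|}\Big).
\]
The first term is $-\pi\dot a+\tO(\e)$. The tensor $j_a\otimes j_a-\frac12|j_a|^2I$ is divergence-free away from $\pm a$. Integrating by parts down to a
small circle around $a$, we find $-\int\nabla\nabla^\perp f:j_a\otimes j_a=\pi ia/|a|^2=\pi\dot a$.

The support of $\nabla^2f$ lies in $\Omega_\xi$, and there $|j_\xi-j_a|\le C|\xi-a|$. So \eqref{coer} shows that each component of $d$ satisfies
\[
\dot d=\int\zeta\cdot(j(u)-j_\xi)+O(|d|+\Sigma_*).
\]
Here $\zeta(s,x)$ is a smooth compactly supported field, depending only on $a(s)$, with bounded derivatives.

2. Write $\zeta=\nabla\phi_1+\nabla^\perp\phi_2$, where $|\nabla^l\phi_i|+|\nabla^l\p_s\phi_i|\le C\langle x\rangle^{-1-l}$. We multiply the $\phi_i$ by $\chi(\e^{1/2}|x|)$. By
\eqref{rough}, this changes the integral by $O(\e^{1/2})$. The term with $\phi_2$ then equals $-2\int\phi_2(J(u)-\pi\delta_\xi-\pi\delta_{-\xi})$, which is $\tO(\e)$.
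Since $j_\xi$ is divergence-free, conservation of mass turns the term with $\phi_1$ into
\[
\frac12\int\phi_1\,\p_s|u|^2=\frac12\frac d{ds}\int\phi_1(|u|^2-1)-\frac12\int\p_s\phi_1\,(|u|^2-1).
\]
Both integrals on the right are $\tO(\e)$, by \eqref{rough}. Gr\"onwall's inequality now gives $|d|\le C\Sigma_*$.
\end{proof}

We iterate the proposition. The function $\Sigma_*$ changes by a factor at most $2$ in time $1/\e$, so
\begin{equation}\label{qq}
|q(s)-q_t(s)|\le C\Sigma_*(t)\langle s-t\rangle^2\qquad\text{for all }s\in\R .
\end{equation}
(For $|s-t|\ge1/\e$ this is trivial.) In particular $|q_m-\xi^2|\le C\Sigma_*$.

If we replace $q$ by $q_t$ in \eqref{Psi}, we obtain the wave $-\frac h2\im(q_tF_\omega e^{-2i\vt})$ with $\omega=2/\lambda(t)$, which rotates rigidly. By \eqref{qq} and the
decay of $\mathcal K$, the replacement changes $\Psi$ and its derivatives at time $t$ by $O_R(h\Sigma_*)$ on $\{R\le r\le2R\}$. So on this annulus
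\begin{equation}\label{rigid}
|\nabla^a(\Psi_t+\lambda^{-1}\Psi_\vt)|\le C_Rh\Sigma_*\qquad(a\le1).
\end{equation}
The Wronskian of the Bessel functions gives $\im(\overline{F_\omega}F_\omega')=-\pi k^4/8r$. For the rigidly rotating wave, it follows that
$\int_0^{2\pi}\Psi_r\Psi_\vt\,r\,d\vt=\pi^2h^2\lambda^2k^4/16$. Since $k=2/\lambda+O(h^2)$, we conclude that
\begin{equation}\label{torque}
-\frac1\pi\int\chi_R'\Psi_r\Psi_\vt=\frac{\pi h^2}{\lambda^2}+O_R(h^2\Sigma_*).
\end{equation}

\section{bounds on low frequencies}\label{s.low}

Define
\[
g_0=\frac{r^p}{R^p+r^p},\qquad\mu_0=\frac{g_0}r,\qquad\cB=\int_0^\tau\!\!\int_{r\ge r_0}\mu_0|w|^2 .
\]
The remainder $w$ has energy of order $\e^\kappa$. The next proposition shows that its smooth averages are much smaller in $L^2_t$ than this suggests.

\begin{proposition}\label{P.low}
Let $\zeta$ be a test function of scale $\nu\in[50r_0,h^{-3}]$. Then
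\[
\int_0^\tau\Big|\nu\int\zeta\sigma\Big|^2dt\lesssim(\nu+\nu^{-N})(\e^{2\kappa}+\e\cB).
\]
If $\int\zeta=0$, the same bound holds for $\int_0^\tau|\int\zeta\varphi|^2dt$.
\end{proposition}

\begin{proof}
We call a function of $t$ \emph{negligible} if the square of its $L^2(0,\tau)$ norm obeys this bound. In particular, a function which is
$\tO((1+\nu^{-N})h\e^\kappa)$ is negligible. In this proof $\chi$ stands for $\chi_{r_1}$.

For $r\ge r_1$ we have $\langle r\rangle r^{-2}\le Cr_1^{-p-1}\mu_0\le C\e^{-2}\mu_0$. With \eqref{Pint} and \eqref{wL2}, this gives
\begin{equation}\label{Nprime}
h^2\int_0^\tau\!\!\int_{r\ge r_1}\langle r\rangle\,\cN'^2\lesssim\e\cB+\e .
\end{equation}

1. We first compute $\int\chi S$, which contains the vortex cores. For $r\ge r_1$, the energy density of $\tilde u$ is
\[
2r^{-2}+2\nabla\vt\cdot\nabla(\tilde\theta-2\vt)+O\big(|\nabla(\tilde\theta-2\vt)|^2+|\nabla|\tilde u||^2+\tilde n^2+h|\tilde n|r^{-2}\big).
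\]
The second term integrates to zero on circles. By \eqref{coer}, $\int\chi e$ therefore differs from $\E_\e(\tilde u)$ by a constant plus $O(\Sigma_*)$. Also
$|\Sigma^\tau|\le\Sigma_*$, by \eqref{H} and Theorem \ref{T.JS}(ii). Let $\bar e(t)$ be a suitable constant plus the mollification of $-\pi\ln|q|$ at unit scale. Using
\eqref{qq}, we obtain
\begin{equation}\label{trace}
\Big|\int\chi e-\bar e\Big|+\Big|\frac{d\bar e}{dt}\Big|\lesssim\e^\kappa,\qquad|\bar e|+\int\chi|S|\lesssim1 .
\end{equation}

For the trace-free part, let $Q=\frac1{\pi h}\int\chi y^2J(u)\,dy$, where $J(u)=\frac12\operatorname{curl}j$. In the variable $x$, the function $\chi y^2/h$ has gradient $O(r_1/\e)$.
So \eqref{jac} gives $Q=\xi^2+\tO(r_1)$, and hence $|Q-q_m|\lesssim\e^\kappa$.

Given $c\in\C$, we test the momentum equation in \eqref{cons} with $-\nabla^\perp(\chi\im(cy^2))$. This field is divergence-free, and equals $\nabla\re(cy^2)$ for $r\le r_1$. In the terms
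containing derivatives of $\chi$, the tensor $S_*$ drops out after integration in $\vt$. Thus
\begin{equation}\label{tracefree}
\int\chi\,\nabla^2\re(cy^2):S=2\pi\im(c\,\dot Q)+O\Big(|c|\int_{r_1<r<2r_1}\cN\Big).
\end{equation}

2. Let $\Gamma$ be the radial function with $\Gamma'=-4(1-\chi)r^{-3}$ and $\Gamma=2r^{-2}$ for $r\ge2r_1$. In polar coordinates one checks that
$\int\Gamma\Delta Z=\int(1-\chi)S_*:\nabla^2Z$.

Fix $t\le\tau$. Let $Z(s)=\cZ(t-s)$, with $\cZ$ as in Lemma \ref{L.kernel}, and put
\[
\Pi(s)=\int(j-\nabla\Phi)\cdot\nabla Z-\big\langle n-n_\Psi+h\Gamma+h\bar e\,\delta_0,\ \p_sZ\big\rangle .
\]
From \eqref{cons}, \eqref{source} and $\Box Z=0$ we get
\begin{align*}
\dot\Pi={}&h\int\chi\nabla^2Z:S-h\bar e\,\Delta Z(0)-2\pi h\im(\dot q_m\p^2Z(0))-h\frac{d\bar e}{ds}\p_sZ(0)\\
&+h\int(1-\chi)\nabla^2Z:(S-S_*)+\frac{h^3}4\int\Delta\Gamma\,\Delta Z+\tO\big(h^3|\nabla^4Z(0)|\big),
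\end{align*}
where $Z(0)$ means evaluation at $y=0$. In the first term we replace $\nabla^2Z$ by its value at the origin, which is
$\frac12\Delta Z(0)I+\nabla^2\re(\p^2Z(0)y^2)$. Then \eqref{kernel}, \eqref{trace} and \eqref{tracefree} yield
\begin{multline*}
\big|\dot\Pi-2\pi h\im\big((\dot Q-\dot q_m)\p^2Z(0)\big)\big|\\
\lesssim(1+\nu^{-N})\,h\Big(\frac{\e^\kappa}{\bar\nu}G(t-s,0)+\frac1{\bar\nu^2}\int G(t-s,r)\big(\cN1_{r\ge r_1}+h^2|\Delta\Gamma|\big)\Big).
\end{multline*}
We integrate over $0<s<t$, and integrate by parts in the term with $\dot Q-\dot q_m$. Since $\int G(s,0)\,ds\le C\bar\nu$, this term and the first one on the
right are $\tO((1+\nu^{-N})h\e^\kappa)$. To $|w|^2$ and $h^2\Delta\Gamma$ we apply the first bound in \eqref{schur}, together with \eqref{wL2}. To $\cN'$ we apply the
second bound, together with \eqref{Nprime}. We conclude that $\Pi(t)-\Pi(0)$ is negligible.

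3. The term $\Pi(0)$, regarded as a function of $t$, is negligible as well. We may replace $j$ by $j-j_\xi$ in its definition. On $\{r\ge r_1\}$, the functions
$j-j_\xi$, $\nabla\Phi$, $n$, $n_\Psi$ and $h\Gamma$ have $L^2$ norm $\tO(\e^{1/6})$ at time $0$, by \eqref{wave0} and the sentence after \eqref{rough}. On $\{r\le r_1\}$ they
have $L^1$ norm $\tO(r_1)$, except for $n_\Psi$. On this disc, $n_\Psi$ and $h\bar e\delta_0$ act on $C^1$ functions with norm $\tO(h)$. The claim follows from
\eqref{kernel} and \eqref{schur0}.

4. Hence $\Pi(t)$ is negligible, and it remains to identify it. In case (I),
\[
\Pi(t)=\nu\int\zeta\sigma+h\nu\int\zeta(\Gamma-2r^{-2}).
\]
The last term vanishes unless $\nu\le8r_1$, and then it is $O(h/\nu)=O(hr_1\nu^{-2})$. This proves the first assertion.

In case (II), $\Pi(t)=\int(j-j_\xi)\cdot\nabla Z+\int\zeta\Phi$ with $Z=\Delta^{-1}\zeta$. This function is even, and harmonic for $r<\nu/4$. Let $Z^*$ be its harmonic conjugate, with
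$Z^*(0)=0$, and let $Y=\nabla Z+\nabla^\perp(\chi_{r_0}Z^*)$. Then $Y=0$ for $r\le r_0$, $\dv Y=\zeta$, and $|Y|\le C\min(r\nu^{-2},\nu^2r^{-3})$.

In the variable $x$, the gradient of $\chi_{r_0}Z^*$ is $O(\e r_0\nu^{-2})$. So by \eqref{jac}, replacing $\nabla Z$ by $Y$ costs $\tO(hr_0\nu^{-2})$. Write $j_\xi=\nabla\theta_\xi$, where
$\theta_\xi=2\vt-\frac h2\im(\xi^2/y^2)+O(h^2r^{-4})$. Then
\[
\int(j-j_\xi)\cdot Y+\int\zeta\Phi=-\int\zeta(\theta-\theta_\xi-\Phi)+h\int n\nabla\theta\cdot Y .
\]
Here $\theta-\theta_\xi-\Phi=\varphi+O(h\Sigma_*r^{-2}+h^2r^{-4})$. The last integral is bounded by
\[
Ch\int|Y|\cN\le Ch\big(r_1\nu^{-2}+\Sigma_*\nu^{-1}+\|\cN'\|_{L^2(r\ge r_1)}\big),
\]
where the first term accounts for $r_0\le r\le r_1$. By \eqref{Nprime}, this is negligible.
\end{proof}

\section{local energy decay}\label{s.decay}

We write $\|w\|_R$ for the norm of $w$ in $L^2(\{R<r<2R\})$. It is essential that the constant $C$ in the next proposition does not depend on $R$.

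\begin{proposition}\label{P.decay}
We have $\cB\lesssim\e^\kappa$, and
\[
\int_0^t\|w\|_R^2\,ds\le CR\,\Sigma_*(t)\qquad\text{for all }t\le\tau .
\]
\end{proposition}

\begin{proof}
1. The equations for $(n,\theta)$ are Hamiltonian, with density $\frac12\rho|\nabla\theta|^2+\frac12n^2+\frac{h^2}{8\rho}|\nabla n|^2$. Put $V=\nabla\bar\theta$ and $\bar\rho=1+h\bar n$. The
remainder in the first order Taylor expansion of this density at $(\bar n,\bar\theta)$ is
\[
H=h\sigma V\cdot\nabla\varphi+\frac\rho2|\nabla\varphi|^2+\frac{\sigma^2}2+\frac{h^2}{8\rho}\Big|\nabla\sigma-\frac{h\sigma}{\bar\rho}\nabla\bar n\Big|^2,\qquad\rho=\bar\rho+h\sigma .
\]
Therefore, for $r\ge r_0$,
\begin{equation}\label{ham}
\sigma_t=\frac{\delta H}{\delta\varphi}-\cR_1,\qquad\varphi_t=-\frac{\delta H}{\delta\sigma}-\cR_2,
\end{equation}
where the $\cR_i$ are the errors made by $(\bar n,\bar\theta)$ in the two equations. Thus $\cR_1=h\dv(\bar nV)$, and $\cR_2$ is read off from \eqref{phase}. By Lemma \ref{L.wave},
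\[
\cR:=|\cR_1|+|\cR_2|+|\nabla\cR_2|\le Ch^2P(r^{-1}+hP),\qquad\text{so that}\quad\int_{r\ge r_0}(r+r^{-1})\cR^2\lesssim h^3 .
\]
Let $\delta=\e^{\kappa/3}$. By Lemma \ref{L.rem}, up to errors $O(\delta|w|^2)$ we have
\[
H=\tfrac12|w|^2,\quad\sigma H_\sigma=\sigma^2,\quad H_{\nabla\varphi}\otimes\nabla\varphi=\nabla\varphi\otimes\nabla\varphi,\quad H_{\nabla\sigma}\otimes\nabla\sigma=b\otimes b .
\]
Also $|H_{\nabla\varphi}|\le C|w|$ and $|\sigma H_{\nabla\sigma}|\le Ch|w|^2$. The derivative of $H$ with respect to its explicit dependence on $y$ satisfies
$|H_y|\le Ch(r^{-2}+hP)|w|^2$.

2. We choose the multiplier. Let
\begin{align*}
X&=(1-\chi_{100r_0})\,g_0\,\big(2-(1+r)^{-1/L}\big)\,y/r,\\
\mu&=\tfrac12(1-\chi_{100r_0})\,\mu_0\Big(1-g_0+\frac rL(1+r)^{-1-1/L}\Big),\qquad f=\tfrac12(\dv X-\mu).
\end{align*}
Since $g_0'=p\mu_0(1-g_0)$, we have $\nabla X\ge\mu I$. Moreover $|\nabla^aX|\le C\mu_0r^{1-a}$ and $|\nabla^af|\le C\mu_0r^{-a}$ for $a\le2$. Finally,
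\begin{equation}\label{mu}
\mu\ge\frac1{CR}\ \text{ on }[R,2R],\qquad\mu_0\le CL\mu+C_R\e^5\ \text{ everywhere}.
\end{equation}
Indeed, $\mu_0\le CL\mu$ for $200r_0\le r\le h^{-3}$, and $\mu_0\le C_R\e^5$ outside this range.

Let $\phi_\nu$, $\nu\in2^{\mathbb Z}$, be a standard radial partition of unity subordinate to the annuli $A_\nu=\{\nu/2<r<2\nu\}$, and let $f_\nu=f\phi_\nu$. Only $\nu\ge50r_0$ occurs.
Put $\eta_\nu=\phi_\nu/\int\phi_\nu$ and $c_\nu=\int\eta_\nu\varphi$. We define
\[
\cM=\int\sigma X\cdot\nabla\varphi+\sum_\nu\int f_\nu\,\sigma\,(\varphi-c_\nu).
\]
By Poincar\'e's inequality on each $A_\nu$, and by \eqref{wL2}, $|\cM|\le C\Sigma_*$.

3. We differentiate $\cM$ using \eqref{ham}. Apart from the terms containing the $\cR_i$, integration by parts gives
\begin{align*}
\frac d{dt}\int\sigma X\cdot\nabla\varphi={}&\int\nabla X:(H_{\nabla\varphi}\otimes\nabla\varphi+H_{\nabla\sigma}\otimes\nabla\sigma)-X\cdot H_y\\
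&+\int(\sigma H_\sigma+\nabla\sigma\cdot H_{\nabla\sigma}-H)\dv X+\sigma H_{\nabla\sigma}\cdot\nabla\dv X,\\
\frac d{dt}\int f_\nu\sigma(\varphi-c_\nu)={}&\int f_\nu(\nabla\varphi\cdot H_{\nabla\varphi}-\sigma H_\sigma-\nabla\sigma\cdot H_{\nabla\sigma})-\sigma H_{\nabla\sigma}\cdot\nabla f_\nu\\
&+\int(\varphi-c_\nu)\nabla f_\nu\cdot H_{\nabla\varphi}-\dot c_\nu\int f_\nu\sigma .
\end{align*}
The principal terms add up to
\[
\nabla X:(\nabla\varphi\otimes\nabla\varphi+b\otimes b)+\frac\mu2\big(\sigma^2+|b|^2-|\nabla\varphi|^2\big)\ge\frac\mu2|w|^2 .
\]
The errors listed in Step 1 contribute $O(\delta\mu_0|w|^2)$, because $h/r+h^2rP\le\e$ for $r\ge r_0$. By the inequalities of Poincar\'e and Young, the terms containing the
$\cR_i$ are bounded by $L^{-2}\int\mu_0|w|^2+\tO(h^3)$. The last two terms in the display are bounded by
\begin{equation}\label{zero}
C\mu_0(\nu)\|w\|_{L^2(A_\nu)}\big(\nu^{-1}\|\varphi-c_\nu\|_{L^2(A_\nu)}+\nu|\dot c_\nu|\big).
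\end{equation}

4. We estimate \eqref{zero}. From \eqref{weq} we obtain
\[
\nu|\dot c_\nu|\le\Big|\nu\int\eta_\nu\sigma\Big|+\e\|w\|_{L^2(A_\nu)}+h^{3/2}.
\]
For $\nu>h^{-3}$, the crude bound by Poincar\'e's inequality shows that the terms \eqref{zero} add up to $O(h^3)$.

For $\nu\le h^{-3}$, we compare $\varphi$ with its mollification at scale $L^{-2}\nu$. For $z\in A_\nu$, let $\zeta_z$ be the even part of the mollifier centered at $z$, minus $\eta_\nu$.
Since $\varphi$ is even,
\[
\nu^{-1}\|\varphi-c_\nu\|_{L^2(A_\nu)}\le L^{-2}\|w\|_{L^2(\nu/4<r<4\nu)}+C\Big(\frac1{|A_\nu|}\int_{A_\nu}\Big|\int\zeta_z\varphi\Big|^2dz\Big)^{1/2}.
\]
The functions $\eta_\nu$ and $\zeta_z$ are test functions of scale $\nu$, up to a factor $L^C$, and $\int\zeta_z=0$. So Proposition \ref{P.low} applies to them. Since $p\ge N+2$,
\[
\sum_{50r_0\le\nu\le h^{-3}}\mu_0(\nu)(\nu+\nu^{-N})\lesssim1 .
\]
By Young's inequality, the sum of the terms \eqref{zero}, integrated over $(0,t)$, is therefore at most
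$CL^{-2}\int_0^t\!\int\mu_0|w|^2+\tO(\e^{2\kappa}+\e\cB)$.

5. We collect these estimates, and use \eqref{mu} to absorb the terms $CL^{-2}\mu_0|w|^2$. This gives
\[
\int_0^t\!\!\int\mu|w|^2\le C\Sigma_*(t)+\tO(\e^{2\kappa}+\e\cB).
\]
Taking $t=\tau$ and using \eqref{mu} again, we find $\cB\lesssim\e^\kappa+\e\cB$, so $\cB\lesssim\e^\kappa$. The right-hand side above is then at most $C\Sigma_*(t)$, and the first
inequality in \eqref{mu} completes the proof.
\end{proof}

\section{balance of energy and angular momentum}\label{s.balance}

We measure the size of the pair by a local angular momentum,
\[
\ell=-\frac1{\pi h}\int\chi_R\,(y^\perp\cdot j-2\rho).
\]
The term $2\rho$ accounts for the circulation at infinity. The energy associated with the wave is
\[
\cC=\int\beta\Big(\tfrac12|\nabla\Psi|^2+\tfrac12n_\Psi\Lambda n_\Psi+\nabla\Psi\cdot\nabla\varphi+\sigma\Lambda n_\Psi\Big).
\]

\begin{lemma}\label{L.values}
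We have $|\ell-\lambda|\le CR\Sigma_*$ and $\E_\e(u)-\E_\e(\tilde u)=\cC+\tO(h)$.
\end{lemma}

\begin{proof}
1. Write $\chi_R=\chi^0+(\chi_R-\chi^0)$. The first part contributes $-\frac1{2\pi}\int\chi^0(x^\perp\cdot j(u)-2|u|^2)\,dx$ to $\ell$. Since $\chi^0x^\perp$ is the rotated gradient
of a compactly supported function, \eqref{jac} and \eqref{rough} allow us to replace $(j(u),|u|)$ by $(j_\xi,1)$, with an error $\tO(\e)$. The circulation of $j_\xi$ on the circle
$|x|=s$ is $4\pi1_{s>|\xi|}$, so the result is $\lambda$.

The second part contributes $-\frac1\pi\int(\chi_R-\chi^0)\,n\,\p_\vt(\theta-2\vt)$, because $\theta-2\vt$ is single-valued. On its support $r\le2R$. By \eqref{coer} and \eqref{Pbd},
$n$ and $\nabla\theta-j_\xi$ have $L^2$ norm $O(\Sigma_*^{1/2})$ there. Also $r(j_\xi-2\nabla\vt)$ has $L^2$ norm $O(\e)$. This proves the first claim.

2. The difference of the kinetic energy densities of $u$ and $\tilde u$ is
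\[
\tfrac12(\rho-|\tilde u|^2)|\nabla\tilde\theta|^2+\rho\big(\nabla\tilde\theta\cdot\nabla(\beta\Psi)+\tfrac12|\nabla(\beta\Psi)|^2\big).
\]
The first term has integral $\tO(h^2)$. In the second, we may replace $\rho$ by $1$ at the cost of $\tO(h)$. We insert $\tilde\theta=2\vt+\varphi+\chi_R\Psi$. The term with $\nabla\vt$
integrates to zero, and the terms supported in $\{R\le r\le2R\}$ are $\tO(h)$. What remains is $\int\beta(\nabla\varphi\cdot\nabla\Psi+\frac12|\nabla\Psi|^2)$.

In the same way, $\tilde n=(n-\beta n_\Psi)(1+\tO(h^2))$ gives $\frac12\int(n^2-\tilde n^2)=\int\beta(\sigma n_\Psi+\frac12n_\Psi^2)+\tO(h)$. The norms of $\nabla|u|$ and $\nabla|\tilde u|$ in
$L^2(r\ge R)$ differ by $\tO(h)$. Finally, replacing $n_\Psi$ by $\Lambda n_\Psi$ costs $\tO(h^2)$.
\end{proof}

\begin{proposition}\label{P.balance}
For $t\le\tau$,
\begin{gather}
\dot\ell=\frac{\pi h^2}{\lambda^2}+O_R\big(h^2\Sigma_*+h\|w\|_R+\|w\|_R^2\big),\label{elldot}\\
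\big[\pi\ln\ell-\cC\big]_0^t\le\int_0^t\big(C\|w\|_R^2+C_Rh^2\Sigma_*\big)ds+\tO(\e).\label{Fdot}
\end{gather}
\end{proposition}

\begin{proof}
1. The field $\chi_Ry^\perp$ is divergence-free. So \eqref{cons} gives the exact identity
\[
\dot\ell=-\frac1\pi\int\chi_R'\Big(\rho\,(\Psi+\varphi)_r(\Psi+\varphi)_\vt+\frac{h^2}{4\rho}n_rn_\vt\Big).
\]
Since $r|\chi_R'|\le C$, it follows that
\begin{equation}\label{ell2}
\dot\ell=-\frac1\pi\int\chi_R'\big(\Psi_r\Psi_\vt+\Psi_r\varphi_\vt+\varphi_r\Psi_\vt\big)+O(\|w\|_R^2)+O_R(h^3).
\end{equation}
Together with \eqref{torque}, this proves \eqref{elldot}.

2. We differentiate $\cC$, using $\Lambda n_\Psi=-\Psi_t$, $\Psi_{tt}=\Lambda\Delta\Psi$ and \eqref{weq}. After integration by parts, the only terms left are those containing the $F_i$ or
derivatives of $\beta$. The commutator of $\Lambda$ with $\beta$ contributes $O_R(h^3)$. Hence
\begin{equation}\label{Cdot}
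\dot\cC=\int\chi_R'\big(\Psi_r\Psi_t+\Psi_r\varphi_t+\varphi_r\Psi_t\big)+O_R\Big(h^3+h^2\int_{r\ge R}P\,\cN\Big).
\end{equation}
For $r\ge R$ we have $h^2P\le C_R(h^{3/2}r^{-1}+h^{5/2})$ and $h^2Pr^{-1}|w|\le hr^{-1}|w|^2+h^3r^{-1}P^2$. With \eqref{Pint}, this yields
\[
h^2\int_{r\ge R}P\,\cN\lesssim h\int\mu_0|w|^2+h^{5/2}.
\]
By Proposition \ref{P.decay}, the time integral of the error in \eqref{Cdot} is $\tO(\e)$.

3. Let $D=\p_t+\ell^{-1}\p_\vt$. Up to the errors just displayed, \eqref{ell2} and \eqref{Cdot} give
\[
\frac d{dt}(\pi\ln\ell-\cC)=-\int\chi_R'\big(\Psi_r\,D\Psi+\varphi_r\,D\Psi+\Psi_r\,D\varphi\big).
\]
We integrate the last term by parts in $t$ and $\vt$:
\[
\int\chi_R'\Psi_r\,D\varphi=\frac d{dt}\int\chi_R'\Psi_r\varphi-\int\chi_R'\varphi\,D\Psi_r .
\]
Since $\Psi$ has mean zero on circles, we may subtract from $\varphi$ its mean on each circle in the two integrals on the right. In particular $\int\chi_R'\Psi_r\varphi=O_R(h)$.

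Every other term now contains $D\Psi$ or $D\Psi_r$. These are $O_R(h\Sigma_*)$, by \eqref{rigid} and Lemma \ref{L.values}. The terms in question are therefore bounded by
\[
C_Rh\Sigma_*(h+\|w\|_R)\le C_Rh^2\Sigma_*+\|w\|_R^2,
\]
and \eqref{Fdot} follows.
\end{proof}

\section{the Gr\"onwall argument}\label{s.end}

\begin{proof}[Proof of Theorem \ref{T1}]
1. Assume that \eqref{H} holds for some $\tau\le t_1$. The energy $\E_\e(u)$ is conserved, and $W_\e(\xi)$ is a constant minus $\pi\ln\lambda$. So Lemma \ref{L.values} gives
\[
\Sigma^\tau(t)-\Sigma^\tau(0)\le\big[\pi\ln\ell-\cC\big]_0^t+CR\Sigma_*(t)+\tO(h).
\]
We insert \eqref{Sigma0}, \eqref{Fdot} and Proposition \ref{P.decay}. Since $\int_0^th^2\Sigma_*\,ds\le\Sigma_*(t)/K$, we obtain
\[
\Sigma^\tau(t)\le\Big(CR+\frac{C_R}K\Big)\Sigma_*(t)+\tO(\e^{1/2}).
\]
We choose $R$ so that $CR\le\frac18$, then $K$ so that $C_R/K\le\frac18$, and finally $\e_0$. Then $\Sigma^\tau\le\frac12\Sigma_*$ on $[0,\tau]$.

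By \eqref{Sigma0}, assumption \eqref{H} holds for $\tau=0$. Since $\Sigma^\tau(t)$ is continuous in $(\tau,t)$, the set of $\tau\in[0,t_1]$ for which \eqref{H} holds is closed. By the
improvement just proved it is also open. So \eqref{H} holds for $\tau=t_1$.

2. By \eqref{elldot} and Lemma \ref{L.values},
\[
\frac d{dt}\ell^3=3\pi h^2+O_R\big(h^2\Sigma_*+h\|w\|_R+\|w\|_R^2\big).
\]
We integrate over a time at most $Th^{-2}$, using Proposition \ref{P.decay} and the Cauchy-Schwarz inequality. The result is
\[
|\xi(t)|^6=\lambda(t)^3=1+3\pi\e^4t+\tO(\e^{\kappa/2})\qquad\text{for }t\le t_1 .
\]
In particular $\frac12<|\xi(t_1)|<\bar a$, so $t_1=T\e^{-4}$. This proves \eqref{law} with $\alpha=\kappa/3$. The other two conclusions are \eqref{jac} and Proposition
\ref{P.period}.
\end{proof}

\end{document}
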